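# A proof of Andrásfai's conjecture, with all extremal graphs and stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the maximum number of edges in a triangle-free graph with $n$ vertices and independence number at most $s$, for all $n$ and all $s>n/3$. This proves a conjecture of Andrásfai from 1962 and completes the determination of the Ramsey–Turán density function of the triangle. We also determine all extremal graphs, confirming a stronger conjecture of Łuczak, Polcyn and Reiher, and we prove a stability theorem.

## 1. Introduction

Let $\mathrm{ex}(n,s)$ be the maximum number of edges in a triangle-free graph $G$ with $n$ vertices and $\alpha(G)\le s$. Mantel's theorem determines it for $s\ge n/2$. Since neighbourhoods are independent, $\mathrm{ex}(n,s)\le ns/2$, and Brandt [2] showed that this is asymptotically sharp for $s\le n/3$.

Andrásfai [1] conjectured that in the remaining range the maximum is attained by a blow-up of one of the *Andrásfai graphs* $\Gamma_k$. The graph $\Gamma_k$ has vertex set $\mathbb Z_{3k-1}$, and two vertices are adjacent if their difference lies in $\{k,\dots,2k-1\}$. A *blow-up* replaces vertices by nonempty independent sets, called classes, and edges by complete bipartite graphs. Put
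$$\theta_k=\frac{k}{3k-1},\qquad g_k(n,s)=\tfrac12k(k-1)n^2-k(3k-4)ns+\tfrac12(3k-4)(3k-1)s^2 .$$
In the explicit form given by Łuczak, Polcyn and Reiher [5], the conjecture says that $\mathrm{ex}(n,s)=g_k(n,s)$ whenever $k\ge2$ and $\theta_k\le s/n<\theta_{k-1}$.

**Previous results.** Andrásfai [1] proved the case $k=2$. Łuczak, Polcyn and Reiher proved the cases $k=3$ [5] and $k=4$ [7]. For general $k$ they covered the range $\theta_k\le s/n\le\theta_k+1/(600k^6)$ [6]. In [6] they also found the optimal blow-ups of Andrásfai graphs and of the so-called Vega graphs, and conjectured that there are no other extremal graphs. In [8] they announced a forthcoming proof of the formula, based on a strengthening of the Brandt–Thomassé theorem. To my knowledge that proof has not appeared.

**New results.**

**Theorem 1.** *If $k\ge2$ and $\theta_k\le s/n<\theta_{k-1}$, then $\mathrm{ex}(n,s)=g_k(n,s)$.*

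Thus the Ramsey–Turán density $\lim_{n}\mathrm{ex}(n,\sigma n)/\binom n2$ is now known for every $\sigma$. It equals $\sigma$ on $(0,1/3]$, equals $2g_k(1,\sigma)$ on $[\theta_k,\theta_{k-1}]$, and equals $1/2$ on $[1/2,1]$.

For fixed $k\ge2$ we give the point $(n,s)\in\mathbb R^2$ the *coordinates*
$$a=(3k-1)s-kn,\qquad b=(k-1)n-(3k-4)s .$$
The range of Theorem 1 is $a\ge0$, $b>0$. Direct calculation gives
$$n=(3k-4)a+(3k-1)b,\qquad s=(k-1)a+kb,\qquad 3s-n=a+b, \tag{1}$$
$$2g_k=ns-ab,\qquad \partial_ng_k=kb,\qquad \partial_sg_k=(3k-4)a. \tag{2}$$

We call Andrásfai graphs and Vega graphs *templates*. Section 2 recalls the Vega graphs, as well as the *index* and the regular weighting $\omega_T$ of a template $T$. For real $a\ge0$ and $b>0$, the following vertex weightings are called *standard for $(n,s)$*.

- **(A)** On $\Gamma_k$: the vertices $0$ and $k$ have weight $b$. The vertices $2k-1$ and $2k$ have weights $b+a'$ and $b+a-a'$, where $0\le a'\le a$. All others have weight $a+b$.
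- **(V)** On a Vega graph $T$ of index $k$: the weighting $b\,\omega_T+a\,\omega_{T-z}$, where $z$ is an optional vertex present in $T$ and $\omega_{T-z}(z)=0$.
- **(R)** If $a=0$, on any template $T$ of index $k$: the weighting $b\,\omega_T$.

**Theorem 2.** *In the range of Theorem 1, the extremal graphs for $\mathrm{ex}(n,s)$ are exactly the blow-ups of templates whose class sizes form a standard weighting for $(n,s)$.*

**Theorem 3.** *Let $k\ge2$, $\theta_k\le\sigma<\theta_{k-1}$ and $\varepsilon>0$. There are $\eta>0$ and $n_0$ such that the following holds. Let $G$ be triangle-free with $n\ge n_0$ vertices, $\alpha(G)\le(\sigma+\eta)n$ and $e(G)\ge(g_k(1,\sigma)-\eta)n^2$. Then changing at most $\varepsilon n^2$ adjacencies turns $G$ into a blow-up of a template whose class proportions are within $\varepsilon$ of a standard weighting for $(1,\sigma)$.*

**Method.** Consider weighted graphs that violate the conjecture by almost the largest possible amount. Adding vertices cannot improve them. By the minimax theorem, this yields a random, almost maximum independent set that avoids any given large independent set with substantial probability. From it we construct a way to remove weight that lowers the independence number at a controlled rate. To second order, this removal increases the violation unless the graphs are almost regular. The almost regular case is excluded by the original Brandt–Thomassé theorem, the only deep result we use.

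Testing extremality by attaching new vertices to independent sets is an idea from [7]. Lemma 6 below is a weighted form of an idea in [5, Lemma 2.2].

## 2. Weighted graphs and templates

All graphs are finite. A *weighting* of $G$ is a function $w\colon V(G)\to[0,\infty)$. Write $w(S)=\sum_{v\in S}w(v)$ and
$$|w|=w(V(G)),\qquad e(w)=\sum_{uv\in E(G)}w(u)w(v),\qquad \alpha(w)=\max_{I\text{ independent}}w(I).$$
The *$w$-degree* of $v$ is $w(N(v))$. For any two real functions $u,w$ on $V(G)$,
$$\sum_v u(v)\,w(N(v))=\sum_v w(v)\,u(N(v)). \tag{3}$$
If $G$ is triangle-free, all $w$-degrees are at most $\alpha(w)$, so
$$2e(w)\le |w|\,\alpha(w). \tag{4}$$

The graph $\Gamma_k$, $k\ge1$, has *index* $k$, and we set $\omega_{\Gamma_k}\equiv1$.

For $i\ge2$ define a graph $\Upsilon_i$ as follows. Start with $\Gamma_i$, whose vertices we call *inner*, and split it into the arcs
$$R_1=\{0,\dots,i-1\},\qquad R_2=\{i,\dots,2i-1\},\qquad R_3=\{2i,\dots,3i-2\}.$$
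Add vertices $x,y,p_1,p_2,p_3,q_1,q_2,q_3$. Add the edge $xy$, all edges $xp_j$ and $yq_j$, and all edges $p_jq_l$ with $j\ne l$. Finally join $p_j$ and $q_j$ to all of $R_j$.

Call $y$ and $2i-1$ the *optional* vertices. A *Vega graph* $T$ arises from $\Upsilon_i$ by deleting $r\in\{0,1,2\}$ optional vertices. It has $3i+7-r$ vertices, and its *index* is $9i-6-r$. For $T=\Upsilon_i$ the weighting $\omega_T$ equals

- $1$ on $x,y,0,2i-1$, and $3$ on the other inner vertices;
- $3i-2$ on $p_1,p_2,q_1,q_2$, and $3i-3$ on $p_3,q_3$.

If $y$ is deleted, add $1$ at $x$ and subtract $1$ at each of $q_1,q_2,q_3$. If $2i-1$ is deleted, add $1$ at $0$ and subtract $1$ at each of $i-1,p_2,q_2$.

We use the following standard facts [3, 6, 8]. Templates are maximal triangle-free and have no twins, that is, no two vertices with the same neighbourhood. Andrásfai graphs are 3-colourable and Vega graphs are not. Every independent set of $\Gamma_k$ lies in a neighbourhood, which is an arc of $k$ consecutive vertices. If $T$ has index $k$, then $|\omega_T|=3k-1$ and every $\omega_T$-degree equals $k$.

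**Theorem** (Brandt and Thomassé [3]; a full proof is also given in [8]). *Every maximal triangle-free graph with $n$ vertices and minimum degree greater than $n/3$ is a blow-up of a template.*

**Lemma 4.** *Let $w$ be a weighting of a triangle-free graph $G$ in which all $w$-degrees exceed $|w|/3$. Let $G'\supseteq G$ be maximal triangle-free on the same vertex set. Then $G'$ is a blow-up of a template $T$. If $j$ is the index of $T$, then $\theta_j|w|$ lies between the least and the greatest $w$-degree in $G'$. In particular, in $G$ we have*
$$\min_v w(N(v))\le\theta_j|w|\le\alpha(w).$$

*Proof.* Perturb $w$ to a positive rational weighting that still satisfies the degree condition, and scale it to integers. The corresponding blow-up of $G'$ is maximal triangle-free, because $G'$ has no isolated vertex. So it is a blow-up of a template $T$. Identifying twins shows that $G'$ is also a blow-up of $T$.

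Let $\bar w$ be the weighting of $T$ given by the class weights. By (3), $\sum_v\omega_T(v)\bar w(N(v))=j|w|$. Hence $\theta_j|w|$ is a weighted average of $w$-degrees in $G'$. For the last assertion, note that neighbourhoods in $G'$ are independent in $G$. ∎

**Lemma 5.** *Let $(G_m,w_m)$ be weighted triangle-free graphs with $|w_m|=1$, $\alpha(w_m)\to s>1/3$ and $e(w_m)\to s/2$. Then $s=\theta_j$ for some $j$.*

*Proof.* We have
$$\eta_m:=\sum_vw_m(v)\bigl(\alpha(w_m)-w_m(N(v))\bigr)\to0,$$
and all summands are nonnegative. The vertices of degree less than $\alpha(w_m)-\sqrt{\eta_m}$ therefore have total weight at most $\sqrt{\eta_m}$. Delete them. The remaining graph has total weight $1-o(1)$, and both its minimum degree and its independence number are $s+o(1)$. By Lemma 4, $s$ is a limit of numbers of the form $\theta_j$. Their only accumulation point is $1/3$. ∎

## 3. Removing weight from almost extremal graphs

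**Lemma 6.** *For every weighted graph $(F,w)$ there is a weighting $\beta\le w$ such that $|\beta|\ge2\alpha(w)-|w|$ and*
$$\beta(V(F)\setminus I)\le\alpha(w)-w(I)\quad\text{for every independent set }I. \tag{5}$$

*Proof.* We first recall Hajnal's lemma [4]. Let $u$ be a weighting, and let a nonempty family of independent sets of maximum $u$-weight have intersection $C$ and union $U$. Then
$$u(C)+u(U)\ge2\alpha(u).$$
This is clear for one set. If a further maximum set $Z$ is added, then $(C\setminus Z)\cup(Z\cap U)$ is independent. Hence $u(C\setminus Z)\le u(Z\setminus U)$, so the union gains at least as much weight as the intersection loses.

Condition (5) says that $\alpha(w-\beta)\le\alpha(w)-|\beta|$, and the reverse inequality always holds. The weightings $0\le\beta\le w$ satisfying (5) form a compact set containing $0$. Choose one with $|\beta|$ maximum, and put $u=w-\beta$.

If a vertex $v$ with $u(v)>0$ belonged to all independent sets of maximum $u$-weight, we could increase $\beta(v)$ slightly. So the intersection of these sets has $u$-weight zero, and Hajnal's lemma gives $2\alpha(u)\le|u|$. That is, $2\alpha(w)-2|\beta|\le|w|-|\beta|$. ∎

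Call a real quadratic form $Q(n,s)$ a *bound* if $e(w)\le Q(|w|,s)$ for every weighted triangle-free graph and every real $s\ge\alpha(w)$. A sequence $(G_m,w_m)$ of weighted triangle-free graphs is *tight for $Q$ at $(n,s)$* if
$$|w_m|\to n,\qquad \limsup\alpha(w_m)\le s,\qquad e(w_m)\to Q(n,s).$$

All three theorems rest on the next statement.

**Proposition 7.** *Let $Q$ be a bound, and let $(G_m,w_m)$ be tight for $Q$ at $(n,s)$, where $n>0$. Suppose that $d=3s-n>0$ and $\mu=\partial_sQ(n,s)>0$. Put*
$$\lambda=\partial_nQ(n,s),\qquad \theta=\frac{s-\lambda}{\mu},\qquad C=\frac1\mu+\frac2d .$$
*Then $\alpha(w_m)\to s$. For every fixed $\tau\in(0,1/(2C)]$ there are weightings $w'_m$ of $G_m$ with $w_m/2\le w_m'\le w_m$ and*
$$|w_m'|\to n-\tau,\qquad \alpha(w_m')\le s-\theta\tau+o(1),\qquad e(w_m')\ge Q(n,s)-\tau s+\tfrac12\theta\tau^2-o(1). \tag{6}$$
*Moreover, $2Q(1,\theta)\ge\theta$.*

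*Proof.* Suppose that $\alpha(w_m)\not\to s$. Then for every small $\varepsilon>0$ we have $\alpha(w_m)\le s-\varepsilon$ along a subsequence, and so $Q(n,s)\le Q(n,s-\varepsilon)$. This contradicts $\mu>0$.

Euler's identity $2Q(n,s)=\lambda n+\mu s$ and (4) give
$$\mu(\theta n-s)=ns-2Q(n,s)\ge0. \tag{7}$$
In particular, $\theta>0$.

We now drop the index $m$ and assume that it is large. Error terms refer to $m\to\infty$ and are uniform over all sets and distributions that occur. Write $\alpha=\alpha(w)$, let $\mathcal I$ be the family of independent sets of $G$, and put
$$\delta(I)=\alpha-w(I)\ge0\qquad(I\in\mathcal I).$$

**Step 1: a random independent set.** Choose $t=t_m>0$ tending to $0$ so slowly that $Q(|w|,\alpha)-e(w)=o(t)$.

Let $h$ be any probability distribution on $\mathcal I$. For each $I\in\mathcal I$ add to $G$ a new vertex with neighbourhood $I$ and weight $t\,h(I)$. The new vertices are pairwise nonadjacent, so the resulting graph is triangle-free. It has total weight $|w|+t$ and edge weight $e(w)+t\sum_Ih(I)w(I)$. Its independence number is $\alpha+t\gamma$, where
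$$\gamma=\max_{X\in\mathcal I}\Bigl(h\{I: I\cap X=\varnothing\}-\frac{\delta(X)}t\Bigr)\in[0,1].$$
Since $Q$ is a bound,
$$e(w)+t\sum_Ih(I)w(I)\le Q(|w|+t,\alpha+t\gamma)=e(w)+t(\lambda+\mu\gamma)+o(t).$$
Substituting $w(I)=s-\delta(I)+o(1)$ gives
$$\gamma+\frac1\mu\sum_Ih(I)\delta(I)\ge\theta-o(1).$$

Consider the finite matrix game with payoff
$$M(X,I)=\mathbf 1[X\cap I=\varnothing]-\frac{\delta(X)}t+\frac{\delta(I)}\mu .$$
We have shown that against every distribution of $I$, some $X$ earns at least $\theta-o(1)$. By the minimax theorem there is a random $X\in\mathcal I$ with $\mathbb E\,M(X,I)\ge\theta-o(1)$ for all $I\in\mathcal I$.

Taking $I$ with $\delta(I)=0$ shows that $\mathbb E\,\delta(X)\le t$. By Markov's inequality, $\delta(X)\le\sqrt t$ with probability at least $1-\sqrt t$. Condition on this event. Then $\delta(X)\le\sqrt t$ always holds, and
$$\mathbb P(X\cap I=\varnothing)\ge\theta-\frac{\delta(I)}\mu-o(1)\quad\text{for all }I\in\mathcal I. \tag{8}$$

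**Step 2: a weighting that meets every large independent set.** Let $Y$ be a possible value of $X$. By (8) with $I=Y$, another possible value of $X$ is disjoint from $Y$. So $G-Y$ has independence number $s+o(1)$ and total weight $n-s+o(1)$.

Lemma 6, applied to $G-Y$, gives $\beta_Y\le w$ with $|\beta_Y|\ge d-o(1)\ge d/2$. By (5), every $I\in\mathcal I$ disjoint from $Y$ satisfies
$$\frac{\beta_Y(I)}{|\beta_Y|}\ge1-\frac{2\delta(I)}d .$$
Put $\xi=\mathbb E\bigl[\beta_X/|\beta_X|\bigr]$. Then $|\xi|=1$ and $0\le\xi\le2w/d$. By (8), every $I\in\mathcal I$ satisfies
$$\xi(I)\ge\mathbb P(X\cap I=\varnothing)-\frac{2\delta(I)}d\ge\theta-C\delta(I)-o(1). \tag{9}$$

**Step 3: subtracting $\xi$.** Let $w'=w-\tau\xi$. Since $\tau\le d/4$, we have $w/2\le w'\le w$. For $I\in\mathcal I$, (9) gives
$$w'(I)\le\alpha-\theta\tau-(1-C\tau)\delta(I)+o(1)\le s-\theta\tau+o(1).$$
Neighbourhoods are independent, so (9) applies to them too. Hence
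$$\begin{aligned}
e(w')&=e(w)-\tau\sum_v\xi(v)\,w(N(v))+\frac{\tau^2}2\sum_v\xi(v)\,\xi(N(v))\\
&\ge e(w)-\tau\alpha+\frac{\theta\tau^2}2+\tau\Bigl(1-\frac{C\tau}2\Bigr)\sum_v\xi(v)\,\delta(N(v))-o(1).
\end{aligned}$$
The last sum is nonnegative, which proves (6).

Finally, $\lambda+\mu\theta=s$ implies
$$Q(n-\tau,s-\theta\tau)=Q(n,s)-\tau s+\tau^2Q(1,\theta). \tag{10}$$
As $Q$ is a bound, the left side is at least $e(w')-o(1)$. Comparing with (6) gives $2Q(1,\theta)\ge\theta$. ∎

## 4. Proof of Andrásfai's conjecture

**Theorem 8.** *For every $k\ge2$ the form $g_k$ is a bound.*

*Proof.* Let $c$ be the supremum of $e(w)-g_k(1,s)$ over all weighted triangle-free graphs with $|w|=1$ and all $s\ge\alpha(w)$. By homogeneity it suffices to show that $c\le0$. By (2) and (4),
$$2\bigl(e(w)-g_k(1,s)\bigr)\le s-2g_k(1,s)=(3k-1)(3k-4)(s-\theta_k)(\theta_{k-1}-s), \tag{11}$$
so $c$ is finite.

Suppose that $c>0$, and take $(G_m,w_m,s_m)$ approaching the supremum. By (11) we may assume that $s_m\to s$ with
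$$\theta_k<s<\theta_{k-1}. \tag{12}$$
The form $Q=g_k+cn^2$ is a bound, and our sequence is tight for $Q$ at $(1,s)$. Let $a,b>0$ be the coordinates of $(1,s)$. By (1) and (2), Proposition 7 applies with
$$\mu=(3k-4)a,\qquad \lambda=kb+2c,\qquad \theta=\frac{(k-1)a-2c}{(3k-4)a}.$$

The coordinates of the point $(1,\theta)$ are
$$a^*=a+(3k-1)(\theta-s),\qquad b^*=k-1-(3k-4)\theta=\frac{2c}a .$$
The last assertion of Proposition 7 and (2) now give
$$0\ge\theta-2Q(1,\theta)=a^*b^*-2c=\frac{2c(3k-1)}a\,(\theta-s).$$
Thus $\theta\le s$, and (7) forces $2Q(1,s)=s$. So $e(w_m)\to s/2$, while $\alpha(w_m)\to s$. By Lemma 5, $s=\theta_j$ for some $j$. This contradicts (12). ∎

*Proof of Theorem 1.* Theorem 8 with $w\equiv1$ gives $\mathrm{ex}(n,s)\le g_k(n,s)$. The blow-up of $\Gamma_k$ of type (A) with $a'=0$ attains this value. This is [5, Fact 1.5], and we check it again in the proof of Theorem 12. ∎

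## 5. The extremal graphs

### 5.1. Iterating Proposition 7

**Lemma 9.** *Let $(G_m,w_m)$ be tight for $g_k$ at a point with coordinates $a\ge0$, $b>0$. Put $\rho=1-\frac1{6(3k-4)}$. For every fixed $j\ge0$ there are weightings $w_m^j$ with $2^{-j}w_m\le w_m^j\le w_m$ such that:*

1. *the sequence $(G_m,w_m^j)$ is tight for $g_k$ at the point with coordinates $(\rho^ja,b)$;*
2. *for every fixed $\kappa<kb$, the vertices of $w_m^j$-degree at most $\kappa$ have total $w_m$-weight $o(1)$.*

*Proof.* If $a=0$, take $w_m^j=w_m$. Otherwise apply Proposition 7 to $Q=g_k$. Here $\theta=\theta_{k-1}$, so $2g_k(1,\theta)=\theta$. Also
$$C=\frac1{(3k-4)a}+\frac2{a+b}\le\frac3a,$$
so we may take $\tau=a/6$. By (6), (10) and Theorem 8, the new sequence is tight at $(n-\tau,s-\theta\tau)$. This point has coordinates $(\rho a,b)$. Repeating the step $j$ times proves the first assertion.

Let $(n',s')$ be the point with coordinates $(\rho^ja,b)$, and suppose that the second assertion fails. Since $w_m^j\ge2^{-j}w_m$, for every small fixed $\gamma>0$ we can, along a subsequence, remove $w_m^j$-weight exactly $\gamma$ from vertices of degree at most $\kappa$. This lowers the edge weight by at most $\gamma\kappa$. By Theorem 8,
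$$g_k(n',s')-\gamma\kappa\le g_k(n'-\gamma,s')=g_k(n',s')-\gamma kb+\tbinom k2\gamma^2 .$$
This is false for small $\gamma$. ∎

### 5.2. Facts about templates

The facts in this subsection concern only templates. We include proofs for completeness.

**Lemma 10.** *If $T$ is a template of index $k$, then $\alpha(\omega_T)=k$.*

*Proof.* Only the upper bound for Vega graphs needs proof. Regard $\omega=\omega_T$ as a weighting of $\Upsilon_i$ that vanishes on the deleted vertices. The neighbourhood of a deleted vertex has weight $k-1$, so all neighbourhoods have weight at most $k$. Note also that $k\ge9i-8$. Let $I$ be independent.

If $I$ meets none of the pairs $\{p_j,q_j\}$, then $\omega(I)\le3i+2\le k$.

If $I$ meets at least two of these pairs, then it contains no $p_j$ or it contains no $q_j$. In this case $I$ lies in the neighbourhood of a vertex that is not inner.

Suppose that $I$ meets exactly one pair $\{p_j,q_j\}$. Its non-inner part lies in $\{p_j,q_j\}$, $\{p_j,y\}$ or $\{q_j,x\}$, and so has weight at most $\omega(p_j)+\omega(q_j)$. Its inner part lies in an arc of $i$ vertices disjoint from $R_j$. If this arc is the inner neighbourhood of some $v\in R_j$, then $\omega(I)\le\omega(N(v))\le k$. Otherwise $j=3$ and the arc is $R_1$ or $R_2$. Then $\omega(I)\le(6i-6)+(3i-2)\le k$. ∎

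We also need the following observation on orders.

$(\ast)$ *If a Vega graph $T$ of index $k$ contains a template $T'$ of index $k-\ell$, where $\ell\in\{0,1\}$, then $|V(T')|=|V(T)|-\ell$.*

Indeed, $\Gamma_{k-\ell}$ has at least $27i-28>3i+7$ vertices, so $T'$ is a Vega graph. Its parameters satisfy $9i'-r'=9i-r-\ell$. This forces $i'=i$ and $r'=r+\ell$.

**Lemma 11.** *The adjacency matrix of every template $T$ is invertible.*

*Proof.* Let $k$ be the index of $T$, and suppose that $f\ne0$ lies in the kernel. Applying (3) to $f$ and $\omega_T$ shows that the entries of $f$ sum to zero. So for a suitable $t>0$ the function $u=\omega_T+tf$ is nonnegative and has support $S\ne V(T)$. We have $|u|=3k-1$, and all $u$-degrees equal $k$.

Two nonadjacent vertices $v,v'\in S$ have a common neighbour $z$ in $T$. Both $N(v)$ and $N(v')$ avoid $N(z)$, so
$$u(N(v)\cap N(v'))\ge3k-(3k-1)>0.$$
Thus $T[S]$ is maximal triangle-free. By Lemma 4 it is a blow-up of a template of index $k$, and that template has fewer vertices than $T$. For $T=\Gamma_k$ this is impossible because Vega graphs are not 3-colourable. For a Vega graph it contradicts $(\ast)$. ∎

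### 5.3. The classification

Theorem 2 is the case $w\equiv1$ of the following result.

**Theorem 12.** *Let $(n,s)\in\mathbb R^2$ have coordinates $a\ge0$, $b>0$. Let $w$ be a strictly positive weighting of a triangle-free graph $G$. Then*
$$|w|=n,\qquad\alpha(w)\le s,\qquad e(w)=g_k(n,s) \tag{13}$$
*if and only if $G$ is a blow-up of a template and the class weights form a standard weighting for $(n,s)$.*

*Proof.* For $z\in\mathbb Z_{3k-1}$ let $\zeta_z$ be the indicator function of $V(\Gamma_k)\setminus\{z-k,z,z+k\}$. The neighbourhoods of $z-k$, $z$ and $z+k$ cover $z$ twice and every other vertex once. Hence
$$\zeta_z(N(v))=k-1-\mathbf 1[v=z]. \tag{14}$$

**Sufficiency.** Type (R) satisfies (13) by Lemma 10. Types (A) and (V) have the form $b\,\omega_T+a\zeta$, where $\zeta$ is a convex combination of $\zeta_0$ and $\zeta_k$, or $\zeta=\omega_{T-z}$, respectively. By (14) and Lemma 10, in both cases $|\zeta|=3k-4$, $\alpha(\zeta)\le k-1$, and every vertex in the support of $\zeta$ has $\zeta$-degree $k-1$. By (1), the total weight is $n$, the independence number is at most $s$, and twice the edge weight is
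$$k(3k-1)b^2+2k(3k-4)ab+(k-1)(3k-4)a^2=ns-ab .$$

**Necessity.** Assume (13). Then $G$ is maximal triangle-free, since an additional edge would contradict Theorem 8.

Apply Lemma 9 to the constant sequence $(G,w)$. As $G$ is fixed and $w$ is strictly positive, for each $j\ge1$ all $w_m^j$-degrees exceed $kb-1/j$ once $m$ is large. Choose $m=m(j)$ large enough, and take a limit point as $j\to\infty$. We obtain a weighting $u\le w$ with $|u|=(3k-1)b$ and $\alpha(u)\le kb$, in which every vertex of $G$ has degree at least $kb$. So all $u$-degrees equal $kb$.

By Lemma 4, $G$ is a blow-up of a template $T$ of index $k$. Passing to class weights, we may assume that $G=T$. Lemma 11 gives $u=b\,\omega_T$. If $a=0$, then $w=u$ is of type (R).

Let $a>0$, and put
$$\zeta=\frac{w-u}a\ge0,\qquad \pi(v)=k-1-\zeta(N(v)).$$
Then $|\zeta|=3k-4$ and $a\pi(v)=s-w(N(v))\ge0$. By (3),
$$\sum_v\omega_T(v)\pi(v)=(k-1)(3k-1)-k(3k-4)=1. \tag{15}$$
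Therefore
$$ab=ns-2e(w)=a\sum_vw(v)\pi(v)=ab+a^2\sum_v\zeta(v)\pi(v),$$
and so
$$\zeta(v)\pi(v)=0\quad\text{for all }v. \tag{16}$$

*Case 1: $T=\Gamma_k$.* By (14), (15) and Lemma 11, $\zeta=\sum_z\pi(z)\zeta_z$. By (16), any two distinct vertices in the support of $\pi$ differ by $\pm k$. The element $k$ generates $\mathbb Z_{3k-1}$, which has order at least $5$. So after a rotation the support of $\pi$ lies in $\{0,k\}$. Thus $w$ is of type (A).

*Case 2: $T$ is a Vega graph.* Let $S$ be the support of $\zeta$. By (15) and (16), $S\ne V(T)$, and all vertices of $S$ have $\zeta$-degree $k-1$. We claim that $\pi(z)\ge1$ for some vertex $z$.

Suppose first that $T[S]$ is not maximal triangle-free. Take nonadjacent $v,v'\in S$ with no common neighbour in $S$, and let $z$ be a common neighbour in $T$. The neighbourhoods of $v,v',z$ are pairwise disjoint within $S$. Hence $\zeta(N(z))\le3k-4-2(k-1)=k-2$, as claimed.

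Suppose next that $T[S]$ is maximal triangle-free. By Lemma 4 it is a blow-up of a template $T'$ of index $k-1$. By $(\ast)$ we have $T[S]=T'$, and Lemma 11 gives $\zeta=\omega_{T'}$ on $S$. So $\pi$ is integer valued, and the claim follows from (15).

Now (15) shows that $\pi$ is the indicator function of $z$ and that $\omega_T(z)=1$. By the definition of $\omega_T$ there are two possibilities.

- The vertex $y$ is present and $z\in\{x,y\}$. Exchanging $x$ with $y$ and each $p_j$ with $q_j$ is then an automorphism of $T$.
- The vertex $2i-1$ is present and $z\in\{0,2i-1\}$. The map $v\mapsto2i-1-v$ on inner vertices, together with $p_1\leftrightarrow p_2$ and $q_1\leftrightarrow q_2$, is then an automorphism of $T$.

So we may assume that $z$ is optional. Then $T-z$ is a Vega graph of index $k-1$. We have $\zeta(z)=0$ by (16), and all vertices of $T-z$ have $\zeta$-degree $k-1$. By Lemma 11, $\zeta=\omega_{T-z}$. Thus $w$ is of type (V). ∎

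## 6. Stability

*Proof of Theorem 3.* Suppose that the theorem fails for some $\sigma$ and $\varepsilon$. Take counterexamples $G_m$ for $\eta=1/m$, with $n_m\to\infty$ vertices. Give every vertex of $G_m$ weight $1/n_m$. By Theorem 8 this sequence is tight for $g_k$ at $(1,\sigma)$. Let $a\ge0$ and $b>0$ be the coordinates of that point.

Fix $j$ so large that
$$n':=(3k-4)\rho^ja+(3k-1)b<3kb,$$
and fix $\kappa$ with $n'/3<\kappa<kb$. Take the weightings $w_m^j$ of Lemma 9, and delete the vertices of $w_m^j$-degree at most $\kappa$. By that lemma, only $o(n_m)$ vertices are deleted. The remaining graph has total $w_m^j$-weight $n'+o(1)$, and all its $w_m^j$-degrees are at least $\kappa-o(1)$.

By Lemma 4, the remaining graph is a spanning subgraph of a blow-up $B_m$ of a template whose index $\ell$ satisfies $\theta_\ell\ge\kappa/n'-o(1)$. Since $\kappa/n'>1/3$, only finitely many templates occur. Pass to a subsequence on which the template is a fixed graph $T$ and the class sizes divided by $n_m$ converge to a weighting $\bar w$ of $T$. Then
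$$|\bar w|=1,\qquad \alpha(\bar w)\le\sigma,\qquad e(\bar w)\ge g_k(1,\sigma).$$
By Theorem 8 the last inequality is an equality. Consequently only $o(n_m^2)$ edges of $B_m$ are missing from $G_m$.

The classes outside the support of $\bar w$ contain $o(n_m)$ vertices. By Theorem 12, the subgraph of $T$ induced by this support is a blow-up of a template $T^*$, with class weights that are standard for $(1,\sigma)$. Merge the classes of $B_m$ accordingly, and put all $o(n_m)$ exceptional vertices into one class. Changing $o(n_m^2)$ adjacencies now turns $G_m$ into a blow-up of $T^*$ whose class proportions converge to a standard weighting. This contradicts the choice of $G_m$. ∎
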